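\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Id}{Id}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\tw}[1]{\langle #1\rangle}

\title{Sharp forms of the conjectures of Griffiths and Kobayashi on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parskip=6pt
\maketitle

\begin{abstract}
Let $E$ be an ample vector bundle of any rank on a projective surface. We prove that $E\otimes(\det E)^t$ is Griffiths positive for $t\geq(\sqrt3-1)/2$. If $E$ has rank two and $c_1(E)^2>2c_2(E)$, then $E$ itself is Griffiths positive. Both constants are optimal on every surface, even if one asks only for Kobayashi semipositivity. The proof combines convex duality, an equation of Hermitian--Yang--Mills type, and a criterion of Nakai--Moishezon type for Griffiths positivity which holds in all dimensions.
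\end{abstract}

\section{Introduction}

Let $X$ be a connected complex projective manifold and $E\to X$ a holomorphic vector bundle of rank $r$. We write $P(E^*)$ for the bundle of lines in the dual $E^*$, so that $E$ is ample when $O_{P(E^*)}(1)$ is. A Hermitian metric of positive Griffiths curvature is a special case of a strongly pseudoconvex Finsler metric of positive Kobayashi curvature, and the existence of either forces ampleness. Griffiths \cite{Gr} and Kobayashi \cite{Ko} proposed the converse implications:
\begin{align*}
&(1)\ \text{ ample $\Longrightarrow$ Griffiths positive.}\\
&(2)\ \text{ ample $\Longrightarrow$ Kobayashi positive.}
\end{align*}
Both hold on curves \cite{Um,CF}, and Wu \cite{Wu2} proved both under pinching conditions on the curvature of tautological line bundles. In general they fail, already in rank two on surfaces. Counterexamples to (1) are due to Du--Xie \cite{DX1} and OpenAI \cite{OA}, and counterexamples to (2) are due to Liu--Wan \cite{LW}.

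It remains to find out how much curvature positivity ampleness does imply. Following Demailly \cite{De1,De2}, we measure this by the power of $\det E$ that has to be added to $E$. By a \emph{twist} we mean a smooth closed real $(1,1)$-form $\alpha$. The formal product $E\tw{\alpha}$ is called Griffiths or Kobayashi (semi)positive if $E$ has a metric whose curvature, normalized by $i/2\pi$, has this property after $\alpha$ is added. This depends only on the class of $\alpha$. For real $t$, we let $E\otimes(\det E)^t$ stand for $E\tw{tc_1(E)}$.

If $E$ is ample, then $E\otimes(\det E)^t$ is Griffiths positive for $t=1$, by Berndtsson \cite{Be} and Mourougane--Takayama \cite{MT}. Griffiths' conjecture was the case $t=0$. To our knowledge, no exponent smaller than $1$ was known to work for all ample bundles in any dimension greater than one. We find the exact exponent on surfaces. Set
$$t_0=\frac{\sqrt3-1}{2}=0.366\ldots$$

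\begin{theorem}\label{thm 1}
If $E$ is an ample vector bundle on a projective surface, then $E\otimes(\det E)^t$ is Griffiths positive for every $t\geq t_0$.
\end{theorem}

The same method proves Griffiths' conjecture itself in a range of Chern numbers, with no hypothesis on curvature.

\begin{theorem}\label{thm 2}
An ample vector bundle $E$ of rank two on a projective surface is Griffiths positive if
$$c_1(E)^2>2c_2(E).$$
The same is true for an ample bundle of rank $r\geq3$ which is slope semistable with respect to $\det E$ and satisfies $(r^2-r+2)c_1(E)^2>2r^2c_2(E)$.
\end{theorem}

For comparison, ampleness alone gives $c_1^2>c_2$. The inequality $c_1^2>2c_2$ occurs in the ampleness criterion of Schneider--Tancredi \cite{ST}. It is also the integral condition in Pingali's vector bundle Monge--Amp\`ere equation, whose relation to Griffiths positivity on surfaces is studied in \cite{Pi}. We do not solve that equation. The next theorem shows that the constants $t_0$ and $2$ are the correct ones for both conjectures, whatever the surface.

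\begin{theorem}\label{thm 3}
Let $X$ be any projective surface.
\begin{enumerate}
\item For each $r\geq2$ and each $t<t_0$, there is an ample bundle $E$ of rank $r$ on $X$ such that $E\otimes(\det E)^t$ is not Kobayashi semipositive.
\item For each $\varepsilon>0$, there is an ample bundle $E$ of rank two on $X$ with $c_1(E)^2>(2-\varepsilon)c_2(E)$ which is not Kobayashi semipositive.
\end{enumerate}
\end{theorem}

For Theorem \ref{thm 3} we follow the strategy of \cite{DX1,LW}, in which an obstructed bundle and an ample bundle are placed in one irreducible family. What is new is a choice of the two bundles that reaches the bound. Their Chern classes are matched by Pell's equation $m^2-3d^2=1$.

Theorems \ref{thm 1} and \ref{thm 2} have two main ingredients. The first is Proposition \ref{key}: on a surface, a bundle with positive slopes and $\ch_2>0$ has a nonzero plurisubharmonic Hermitian form on its dual. If there were none, the Hahn--Banach theorem would give a matrix-valued $(1,1)$-form pairing negatively with the curvature of every metric. We choose a metric whose mean curvature is the trace of that form, and the Hodge--Riemann relations show that the pairing is positive. For line bundles, arguments of this kind go back to Buchdahl \cite{Bu}, Lamari \cite{La} and Chiose \cite{Ch}. Convex duality for Griffiths positivity was formulated by Du--Xie \cite{DX2}, and the equation we use is that of Wang--Yang--Yau \cite{WYY}.

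The form so obtained may be singular and degenerate. The second ingredient produces a smooth metric from such forms. It is an analogue for vector bundles of the gluing principle for K\"ahler currents used by Demailly--P\u{a}un \cite{DP}. Singular metrics are defined in Subsection \ref{singular}.

\begin{theorem}\label{thm 4}
Let $X$ be a projective manifold of any dimension with a K\"ahler form $\omega$. Then $E\tw\alpha$ is Griffiths positive if and only if the following holds. For each irreducible subvariety $A\subset X$ of positive dimension, there exist a projective resolution $\nu:Y\to A$, a number $\varepsilon>0$, and a filtration of $\nu^*E$ by subbundles whose successive quotients, twisted by $\nu^*(\alpha-\varepsilon\omega)$, have Griffiths semipositive singular metrics.
\end{theorem}

Proposition \ref{key} is special to surfaces. In dimension at least three, Theorem \ref{thm 3} applied to products, together with \cite{Be,MT}, places the optimal exponent in $[t_0,1]$, and we do not determine it.

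One consequence of Theorem \ref{thm 2} is that a surface of positive signature with ample cotangent bundle has a Hermitian metric of negative holomorphic bisectional curvature. This and other examples are in Section \ref{examples}.

We prove Theorem \ref{thm 1} in Section \ref{pf1} and Theorem \ref{thm 2} in Section \ref{pf2}, granting Theorem \ref{thm 4}. Theorem \ref{thm 3} is proved in Section \ref{pf3}. The proof of Theorem \ref{thm 4}, in Section \ref{pf4}, uses only Subsections \ref{hermitian} and \ref{singular}.

\section{Preliminaries}

We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and identify real $(1,1)$-forms with Hermitian forms so that $dd^c\phi(\xi,\bar\xi)=\phi_{\xi\bar\xi}$. We abbreviate plurisubharmonic to psh. A modification is a birational morphism of projective manifolds. Chern characters of twisted bundles are defined by $\ch(V\tw\beta)=\ch(V)e^{\beta}$.

\subsection{Hermitian metrics}\label{hermitian}

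Let $V$ be a holomorphic vector bundle of rank $k$ over a connected manifold $Y$, and $\beta$ a twist. We always work with Hermitian forms $H$ on the dual $V^*$, and write $H(v)=H(v,v)$. Locally let $\beta=dd^c\phi$, and let $K$ be the matrix of $e^\phi H$ in a holomorphic frame. For smooth $H$, a tangent vector $\xi$, and $v,w\in\CC^k$, put
\begin{equation}\label{levi}
L_H(\xi,v,w)=e^{-\phi}\big(v^*K_{\xi\bar\xi}v+2\operatorname{Re}w^*K_\xi v+w^*Kw\big).
\end{equation}
Up to the factor $e^{-\phi}$, this is the Levi form of the function $e^\phi H$ on the total space of $V^*$, at the point $v$ and in the direction $(\xi,w)$. It is linear in $H$. For $H\geq0$ define
$$q_H(\xi,v)=\inf_w L_H(\xi,v,w),$$
which is independent of the frame and of $\phi$. If $H$ is a metric with Chern curvature $\Theta(H)$, completing the square gives
$$q_H(\xi,v)=H\big(R_H(\xi,\bar\xi)v,v\big),\qquad R_H:=\beta\otimes\Id-\frac{i}{2\pi}\Theta(H).$$
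The form $R_H$ is the transpose of the curvature of $V\tw\beta$. Hence $V\tw\beta$ is Griffiths positive exactly when some smooth metric $H$ has $q_H(\xi,v)>0$ for all nonzero $\xi,v$. From (\ref{levi}) we get
\begin{align}
q_{H+H'}&\geq q_H+q_{H'},\label{sum}\\
q_{e^\psi H}(\xi,v)&=e^\psi\big(q_H(\xi,v)+\psi_{\xi\bar\xi}H(v)\big).\label{conformal}
\end{align}
Restricting $H$ to a subbundle can only increase $q_H$. Pulling $H$ back by a surjection of bundles pulls back $q_H$.

\subsection{Singular metrics}\label{singular}

A \emph{psh form for $V\tw\beta$} is a function $H:V^*\to[0,\infty)$ which is a Hermitian form on each fiber, and such that $e^\phi H$ is psh for local potentials $\phi$ of $\beta$. It is \emph{nondegenerate} if $\det H\not\equiv0$. A Griffiths semipositive singular metric on $V\tw\beta$ is by definition the dual of a nondegenerate psh form.

By convolving the matrix of $e^\phi H$ in the base variables and adding a small multiple of the identity, we write it locally as a decreasing limit of smooth Griffiths seminegative metrics. Therefore $\log(e^\phi H)$ and $\log\det(e^\phi H)$ are psh or identically $-\infty$. In particular, $H$ stays psh when $\beta$ is increased. If $Y$ is compact and $H$ is nondegenerate, then $c_1(V\tw\beta)$ is pseudoeffective. Convolution also shows that a Hermitian form with measure coefficients is represented by a psh form if (\ref{levi}) is a nonnegative distribution for all constant $\xi,v,w$.

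\begin{lemma}\label{kernel}
Let $Y$ be projective and let $H\not\equiv0$ be a psh form for $V\tw\beta$. After pulling back by a modification, $V$ has a nonzero subbundle $S$ such that $S\tw\beta$ has a nondegenerate psh form.
\end{lemma}

\begin{proof}
Let $D\subset V^*$ be the set of points near which $H^{-k}$ is not integrable. It is analytic and contained in $\{H=0\}$ by \cite[Theorem 4.4.5]{Ho}. Being a cone, it is algebraic. On a single fiber, $H_y^{-k}$ fails to be integrable near each point of $\ker H_y$. So Fubini's theorem gives $D_y=\ker H_y$ for almost every $y$.

For each $l$, the pairs $(y,\Pi)$ with $D_y=\Pi$ form a constructible subset of the bundle of $l$-planes in $V^*$, and this subset injects into $Y$. For some $l<k$ its image has positive measure, so $y\mapsto D_y$ defines a rational section of that Grassmann bundle. After a modification we obtain a subbundle $W\subset V^*$ of rank $l$ which equals $\ker H$ almost everywhere. The psh function $e^\phi H|_W$ vanishes almost everywhere, hence everywhere. So $H$ descends to a nondegenerate form on $V^*/W$. This form is psh, since locally it is the restriction of $H$ to a holomorphic complement of $W$. Take $S=(V^*/W)^*$.
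\end{proof}

\subsection{Finsler metrics}

Let $G$ be a strongly pseudoconvex Finsler metric on $E$, with the convention $G(\lambda e)=|\lambda|^2G(e)$. The form $dd^c\log G$ descends to $P(E)$ and is positive on the fibers. The Kobayashi curvature at $[e]\in P(E_x)$ is
\begin{equation}\label{kob}
\theta(\xi,\bar\xi)=-\min_{\tilde\xi}\,dd^c\log G(\tilde\xi,\bar{\tilde\xi}),
\end{equation}
where $\tilde\xi$ runs over the lifts of $\xi\in T_xX$ at $[e]$; see \cite[Section 2.1]{Wu2}. Thus $E\tw\alpha$ is Kobayashi semipositive if $\theta+\alpha\geq0$ for some $G$. The next fact is known (compare \cite{Wu1,LW}).

\begin{lemma}\label{norm}
If $E\tw\alpha$ is Kobayashi semipositive, then $E^*$ has a continuous fiberwise norm $N$ such that $e^{\phi/2}N$ is psh for local potentials $\phi$ of $\alpha$.
\end{lemma}

\begin{proof}
Let $N(v)=\max_{e\neq0}|v(e)|/G(e)^{1/2}$, which is a continuous norm. Fix $0\neq v_0\in E_x^*$ and a vector $e_0$ where the maximum is attained. The minimizing lift in (\ref{kob}) is linear in $\xi$, so there is a local holomorphic section $e(z)$ through $e_0$ with $dd^c\log G(e(z))=-\theta$ at $x$. The function
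$$\log|v(e(z))|^2-\log G(e(z))+\phi(z)$$
is smooth near $v_0$. It is at most $\log N^2+\phi$, with equality at $v_0$, and its Levi form at $v_0$ is $\theta+\alpha\geq0$. A continuous function with such a minorant at every point is psh.
\end{proof}

\subsection{Slopes and Chern numbers}\label{slopes}

Let $c$ be a nef integral class with $c^2>0$ on a projective surface $Y$. We normalize degrees by $\deg N=c_1(N)\cdot c/c^2$. The \emph{$c$-slopes} of a torsion-free sheaf $N$ are the slopes $\mu_i$ of its Harder--Narasimhan factors with respect to $c$. Let $r_i$ be the ranks of these factors. Bogomolov's inequality holds for $c$-semistable sheaves \cite[Theorem 7.3.3]{HL}, and together with the Hodge index theorem it gives
\begin{equation}\label{bogomolov}
2\ch_2(N\tw{tc})\leq c^2\sum_i r_i(\mu_i+t)^2.
\end{equation}

Now let $E$ be ample on a surface $X$, let $\nu:Y\to X$ be a modification, and write $c$ for both $c_1(E)$ and its pullback. Degrees and $c$-slopes of sheaves on $Y$ can be computed away from the preimage of any finite subset of $X$. So they are not affected when we pass to a further modification in order to turn a saturated subsheaf into a subbundle.

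Let $F\neq0$ be a quotient bundle of $\nu^*E$. The map $P(F^*)\to P(E^*)$ is generically injective, so $O_{P(F^*)}(1)$ is nef and big. Its top self-intersection is $c_1(F)^2-c_2(F)$. By the Hodge index theorem,
\begin{equation}\label{segre}
2\ch_2(F)=2\big(c_1(F)^2-c_2(F)\big)-c_1(F)^2>-c^2(\deg F)^2.
\end{equation}
Moreover $E\tw{-2\varepsilon c}$ is ample for small $\varepsilon>0$, so $F\tw{-2\varepsilon c}$ is nef. Hence every nonzero torsion-free quotient of $F\tw{-\varepsilon c}$ has positive degree, both for $c$ and for any K\"ahler class on $Y$.

\subsection{Prescribed mean curvature}

Let $(Y,\omega)$ be a compact K\"ahler manifold and $\Lambda$ the trace with respect to $\omega$. We write $\mu_{\min}(V\tw\beta)>0$ if all nonzero torsion-free quotients of $V\tw\beta$ have positive $\omega$-degree. Li--Zhang--Zhang \cite{LZZ} proved that every holomorphic bundle has metrics whose mean curvature is bounded below by constants arbitrarily close to its least Harder--Narasimhan slope, suitably normalized. Using the harmonic representative of $\beta$, we get
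\begin{equation}\label{lzz}
\mu_{\min}(V\tw\beta)>0\quad\Longrightarrow\quad \Lambda R_{H_0}>0\ \text{ for some smooth metric $H_0$ on $V^*$.}
\end{equation}

If $P=\sum p_i\otimes\bar p_i\in V^*\otimes\overline{V^*}$, we denote by $PH$ the $H$-self-adjoint endomorphism $v\mapsto\sum H(v,p_i)p_i$ of $V^*$. For $\beta=0$, the following is the theorem of Wang--Yang--Yau \cite{WYY}. We include a proof because we need the twist.

\begin{lemma}\label{pde}
Assume $\mu_{\min}(V\tw\beta)>0$. For each smooth positive definite section $P$ of $V^*\otimes\overline{V^*}$, there is a smooth metric $H$ on $V^*$ with $\Lambda R_H=PH$.
\end{lemma}

\begin{proof}
Take $H_0$ from (\ref{lzz}) and define $P_0>0$ by $\Lambda R_{H_0}=P_0H_0$. We apply the continuity method to $\Lambda R_H=P_sH$, where $P_s=(1-s)P_0+sP$ and $0\leq s\leq1$.

At a solution $H$, vary the metric in the direction $H(u\,\cdot,\cdot)$ with $u$ self-adjoint. By the K\"ahler identities, the linearized operator is $u\mapsto-\kappa\,\partial_H^*\partial_Hu-(P_sH)u$ with a constant $\kappa>0$. It is an elliptic operator of index zero on self-adjoint endomorphisms. Pairing with $u$ shows that it is injective, because $\tr((P_sH)u^2)>0$ wherever $u\neq0$. This proves openness.

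For closedness, let $\lambda$ be the maximum over $Y$ of the eigenvalues of a solution $H$ relative to $H_0$, attained at an eigenvector $e$. The function $e^\phi(\lambda H_0-H)$ on $V^*$ has a minimum at $e$, so $q_H(\cdot,e)\leq\lambda q_{H_0}(\cdot,e)$. Taking traces and using the equations, we find
$$\lambda^2H_0\big((P_sH_0)e,e\big)=H\big((P_sH)e,e\big)\leq\lambda H_0\big((P_0H_0)e,e\big).$$
At the minimum of the eigenvalues the inequality is reversed. Therefore $C^{-1}H_0\leq H\leq CH_0$ uniformly in $s$, and $\Lambda\Theta(H)$ is uniformly bounded. These two bounds imply a uniform $C^{1,1/2}$ bound on $H$ by \cite[Proposition 1]{BS}. Schauder estimates then control all derivatives.
\end{proof}

\section{Proof of Theorem \ref{thm 1}}\label{pf1}

We begin with the existence of psh forms.

\begin{proposition}\label{key}
Let $(Y,\omega)$ be a compact K\"ahler surface. If $\mu_{\min}(V\tw\beta)>0$ and $\ch_2(V\tw\beta)>0$, then $V\tw\beta$ has a nonzero psh form.
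\end{proposition}

\begin{proof}
Let $\mathcal Q$ be the real vector bundle of functions $Q(\xi,v)$ which are Hermitian forms in $\xi\in T_yY$ and in $v\in V^*_y$ separately. For fixed $v$, we view $Q(\cdot,v)$ as a real $(1,1)$-form. The dual of $\mathcal Q$, with values in top forms, consists of the tensors $\Omega=\sum_i\tau_i\otimes p_i\otimes\bar p_i$ with $\tau_i$ real $(1,1)$-forms and $p_i\in V_y^*$. The pairing is
$$(Q,\Omega)=\sum_iQ(\cdot,p_i)\wedge\tau_i.$$
Call $\Omega$ \emph{separable} if it can be written with all $\tau_i\geq0$. The separable tensors form a closed convex cone, which is the dual of the cone $\{Q\geq0\}$. For a metric $H$, we form the endomorphism-valued $(1,1)$-form $\Omega H$ as in Lemma \ref{pde}. Then $(q_H,\Omega)=\tr(R_H\wedge\Omega H)$. For separable $\Omega$ we also have
\begin{equation}\label{square}
\tr(\Omega H\wedge\Omega H)=\sum_{i,j}|H(p_i,p_j)|^2\,\tau_i\wedge\tau_j\geq0.
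\end{equation}

Fix a background metric $h$ on $V^*$, and call a smooth metric $H$ normalized if $\int_Y\tr_hH\,\omega^2=1$. By (\ref{sum}), the set
$$\mathcal A=\{Q\in C^\infty(Y,\mathcal Q):Q\leq q_H\text{ for some normalized }H\}$$
is convex. It is enough to show that $0$ lies in its closure for the weak topology of distributions. Indeed, suppose $Q_i\to0$ is a net with $Q_i\leq q_{H_i}$. A subnet of the $H_i$ converges weakly to a matrix-valued measure $H$ of mass one. For constant $\xi,v,w$ in a chart, we have $L_{H_i}(\xi,v,w)\geq Q_i(\xi,v)$, so $L_H(\xi,v,w)\geq0$ in the limit. Thus $H$ is a nonzero psh form.

Suppose that $0$ is not in the closure. By the Hahn--Banach theorem there is a \emph{smooth} $\Omega$ with $\int_Y(Q,\Omega)\leq-1$ for all $Q\in\mathcal A$. Since $\mathcal A$ is stable under subtracting nonnegative sections, $\Omega$ is separable at every point.

We may assume $\Lambda\Omega>0$. To see this, use a partition of unity to choose a finite sum $\Omega_0$ of terms $\rho\,i\,dz_j\wedge d\bar z_j\otimes p\otimes\bar p$ with $\Lambda\Omega_0>0$. Here $\rho\geq0$ is supported in a chart and $p$ belongs to a holomorphic frame. The inequality $q_H(\xi,p)\leq L_H(\xi,p,0)$ and integration by parts give $\int_Y(q_H,\Omega_0)\leq C$ for all normalized $H$. After adding a small multiple of $\Omega_0$ to $\Omega$, we therefore have $\Lambda\Omega>0$ and
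\begin{equation}\label{negative}
\int_Y\tr(R_H\wedge\Omega H)<0\quad\text{for every smooth metric $H$.}
\end{equation}

Now apply Lemma \ref{pde} with $P=\Lambda\Omega$. For the resulting metric $H$, the self-adjoint form $\Phi=R_H-\Omega H$ satisfies $\Lambda\Phi=0$. In an orthonormal basis of self-adjoint endomorphisms, the coefficients of $\Phi$ are real primitive $(1,1)$-forms. On a surface such forms have nonpositive square, so $\tr(\Phi\wedge\Phi)\leq0$. Expanding this and using (\ref{square}), we obtain
$$2\int_Y\tr(R_H\wedge\Omega H)\geq\int_Y\tr(R_H\wedge R_H)+\int_Y\tr(\Omega H\wedge\Omega H)\geq2\ch_2(V\tw\beta)>0.$$
This contradicts (\ref{negative}).
\end{proof}

Since the form in Proposition \ref{key} can be degenerate, we must also control $\ch_2$ of certain quotients. The next lemma says which ones, and it will be used again in Section \ref{pf2}.

\begin{lemma}\label{reduction}
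Let $E$ be ample on a projective surface $X$, let $c=c_1(E)$, and let $t\geq0$. Assume $\ch_2(F\tw{tc})>0$ for every modification $\nu:Y\to X$ and every exact sequence of bundles
\begin{equation}\label{exact}
0\to S\to\nu^*E\to F\to0
\end{equation}
in which $\rk F\geq2$ and all $c$-slopes of $S$ are at least $-t$ (we allow $S=0$). Then $E\tw{tc}$ is Griffiths positive.
\end{lemma}

\begin{proof}
Choose a K\"ahler form $\omega\in c$. We check the condition in Theorem \ref{thm 4} for $\alpha=t\omega$. If $A$ is a curve with normalization $\nu$, then $\mu_{\min}(\nu^*E\tw{(t-\varepsilon)\nu^*\omega})>0$ for small $\varepsilon$ by ampleness. So (\ref{lzz}) gives a smooth positively curved metric, and the trivial filtration works.

For $A=X$ we build the filtration from the bottom. Suppose $S\subsetneq\nu^*E$ is a subbundle which already has a filtration of the required kind; at the start $S=0$. Let $S'$ be one of its graded pieces. A torsion-free quotient of $S'$ becomes a quotient bundle $S''$ on a modification. Restriction to $(S'')^*$ gives a nondegenerate psh form, so $c_1(S''\tw{tc})$ is pseudoeffective and has nonnegative degree. Hence all $c$-slopes of each $S'$, and so of $S$, are at least $-t$.

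It follows that $F=\nu^*E/S$ has $\ch_2(F\tw{tc})>0$. This is the assumption if $\rk F\geq2$, and if $\rk F=1$ it holds because $F$ is nef and big. By Subsection \ref{slopes}, Proposition \ref{key} applies to $F\tw{(t-\varepsilon)\nu^*\omega}$ for small $\varepsilon$ and any K\"ahler form on $Y$. Lemma \ref{kernel} then gives, on a further modification, a nonzero subbundle of $F$ with a nondegenerate psh form for this twist. Its preimage in $\nu^*E$ extends the filtration. The process stops after at most $r$ steps, and we keep the smallest $\varepsilon$ that was used.
\end{proof}

To prove Theorem \ref{thm 1}, let $t\geq t_0$, so that $2t^2+2t-1\geq0$. Consider a sequence (\ref{exact}) as in Lemma \ref{reduction}. Let $S_+\subset S$ be the term of the Harder--Narasimhan filtration which carries the positive $c$-slopes. After a modification it is a subbundle. With $V=\nu^*E/S_+$ and $N=S/S_+$, we have an exact sequence
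$$0\to N\to V\to F\to0.$$
The number $f=\deg V=1-\deg S_+$ lies in $(0,1]$, and (\ref{segre}) applied to $V$ gives
$$2\ch_2(V\tw{tc})>c^2\big(-f^2+2tf+t^2\rk V\big).$$
The $c$-slopes of $N$ lie in $[-t,0]$, so (\ref{bogomolov}) gives $2\ch_2(N\tw{tc})\leq c^2t^2\rk N$. We subtract and use $\rk F\geq2$:
$$2\ch_2(F\tw{tc})>c^2\big(-f^2+2tf+2t^2\big).$$
The expression in parentheses is concave in $f$. Its values at $f=0$ and $f=1$ are $2t^2$ and $2t^2+2t-1$, both nonnegative. So $\ch_2(F\tw{tc})>0$, and Theorem \ref{thm 1} follows from Lemma \ref{reduction}.

\section{Proof of Theorem \ref{thm 2}}\label{pf2}

We apply Lemma \ref{reduction} with $t=0$. If $r=2$, the only quotient to consider is $F=\nu^*E$, and $2\ch_2(F)=c_1(E)^2-2c_2(E)>0$.

If $r\geq3$, then $S$ in (\ref{exact}) has rank at most $r-2$. Its $c$-slopes are nonnegative, and they are at most $1/r$ because $E$ is semistable. By (\ref{bogomolov}),
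$$2\ch_2(F)\geq c_1(E)^2-2c_2(E)-\frac{r-2}{r^2}\,c_1(E)^2=\frac{(r^2-r+2)c_1(E)^2-2r^2c_2(E)}{r^2}>0.$$
In both cases $E$ is Griffiths positive.

\section{Proof of Theorem \ref{thm 3}}\label{pf3}

We construct bundles on $\PP^2$ and pull them back by a fixed finite surjective morphism $g:X\to\PP^2$. Let $(m,d)$ be one of the infinitely many solutions in positive integers of
$$m^2-3d^2=1,\qquad d\geq15.$$
The numbers $m$ and $d$ have opposite parity, so $\ell=(m-1-d)/2$ is an integer. We have $\ell\geq5$, and $\ell/d\to t_0$ as $d\to\infty$. Recall that for bundles of rank two, $4c_2-c_1^2$ is unchanged by tensoring with a line bundle.

Let $\pi:\PP^1\times\PP^1\to\PP^2$ be the quotient by the exchange of factors, so that $\pi^*O(1)=O(1,1)$. The Schwarzenberger bundle $\pi_*O(m,0)$ has rank two, $c_1=m-1$ and $c_2=m(m-1)/2$ \cite{Sw}. It is stable, because $c_1>0$ and $H^0(O(m-1,-1))=0$. Next, let $f:\PP^2\to\PP^2$ be a morphism with $f^*O(1)=O(d)$. The bundle $f^*(T_{\PP^2}(-1))$ is the cokernel of a map $O(-d)\to O^{3}$. It is globally generated, with $c_1=d$ and $c_2=d^2$. It is stable, since it has no sections after tensoring with $O(-1)$. Put
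$$B_0=\pi_*O(m,0)\otimes O(1-\ell),\qquad B_1=f^*(T_{\PP^2}(-1))\otimes O(1).$$
Both are stable, with $c_1=d+2$ and $4c_2-c_1^2=m^2-1=3d^2$, and $B_1$ is ample.

\begin{lemma}\label{deform}
For each real $y<\ell-1$, there is an ample stable bundle $B$ on $\PP^2$ with the Chern classes of $B_0$ and the following property: $g^*B^*$ has no continuous norm $N$ such that $e^{\phi/2}N$ is psh for local potentials $\phi$ of $y\,g^*\omega_{FS}$. Here $\omega_{FS}\in c_1(O(1))$ is the Fubini--Study form.
\end{lemma}

\begin{proof}
The moduli space of stable rank two bundles on $\PP^2$ with given Chern classes is smooth and irreducible \cite{Ba,Hu}. Hence $B_0$ and $B_1$ are members of an algebraic family $(B_s)$ of stable bundles over a smooth irreducible variety, namely the open subset of the Quot scheme lying over the moduli space. Ampleness is a Zariski open condition, so there are ample members $B_{s_i}$ with $s_i$ converging to the parameter of $B_0$ in the Euclidean topology.

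Suppose that each $g^*B_{s_i}^*$ has a norm $N_i$ as in the statement. Fix a smooth metric on the family, and scale $N_i$ so that its maximum on the unit sphere bundle is $1$. In local holomorphic trivializations of the family, the functions $e^{\phi/2}N_i$ are nonnegative, psh and locally uniformly bounded. A subsequence converges in $L^1_{\rm loc}$, and the limits define a function $N$ on $g^*B_0^*$ with $e^{\phi/2}N$ psh. By the sub-mean value inequality and the normalization, $N\not\equiv0$. The relations
$$N(\lambda v)=|\lambda|N(v),\qquad N(v+v')\leq N(v)+N(v')$$
hold almost everywhere. They therefore hold everywhere, since both sides are psh after multiplication by $e^{\phi/2}$. So $N$ is a seminorm on each fiber, and it is nonzero on the fibers over a set of positive measure.

Let $Y$ be a resolution of a component of $X\times_{\PP^2}(\PP^1\times\PP^1)$ which dominates $X$, and let $p:Y\to\PP^1\times\PP^1$ be the projection. Evaluation on the two sheets of $\pi$ gives a map
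$$\pi^*B_0\to L_1\oplus L_2,\qquad L_1=O(m+1-\ell,1-\ell),\quad L_2=O(1-\ell,m+1-\ell),$$
which is an isomorphism off the diagonal. Pull $N$ back to $Y$, and then to $p^*L_1^*\oplus p^*L_2^*$ by the dual map. By the triangle inequality, it cannot vanish identically on both summands. Suppose it is nonzero on the first; the other case is symmetric. Then $p^*(c_1(L_1)+y\,c_1(O(1,1)))$ is pseudoeffective. But its intersection with the nef class $p^*c_1(O(1,0))$ is $(1-\ell+y)\deg p<0$. So one of the $B_{s_i}$ has the required property.
\end{proof}

For part 1 of Theorem \ref{thm 3}, take $d$ so large that $y=t(d+r)<\ell-1$, and let $B$ be given by Lemma \ref{deform}. The bundle $E=g^*(B\oplus O(1)^{r-2})$ is ample, and $\det E=g^*O(d+r)$. If $E\otimes(\det E)^t$ were Kobayashi semipositive, the norm from Lemma \ref{norm}, restricted to $g^*B^*$, would contradict Lemma \ref{deform}.

For part 2, take $y=\ell-2$ and $E=g^*(B\otimes O(\ell-2))$. This bundle is ample, and it is not Kobayashi semipositive by the same two lemmas. Since $c_1(B\otimes O(\ell-2))=m-3$,
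$$\frac{c_1(E)^2}{c_2(E)}=\frac{4(m-3)^2}{(m-3)^2+m^2-1},$$
which tends to $2$ as $m\to\infty$.

\section{Proof of Theorem \ref{thm 4}}\label{pf4}

The condition is necessary, as one sees by pulling back a smooth metric. For the converse, fix a smooth metric $h$ on $E^*$. In this section $q$ is always formed with the twist $\alpha$ and evaluated on unit vectors. For a smooth metric $H$ on $E^*$, it is then a continuous function $q_H$ on the compact space
$$\Gamma=P(TX)\times_XP(E^*).$$
A closed set $\Sigma\subset\Gamma$ is \emph{good} if $q_H>0$ on $\Sigma$ for some smooth metric $H$. We write $\Gamma|_Z$ for the part of $\Gamma$ over $Z\subset X$. We must show that $\Gamma$ is good.

We will use that, for a tuple $f$ of sections of a positively curved line bundle, $dd^c\log(|f|^2+\eta^2)\geq-C\omega$ with $C$ independent of $\eta>0$.

\begin{lemma}\label{union}
Let $Z\subset X$ be a closed algebraic set. If $\Sigma$ and $\Gamma|_Z$ are good, then so is their union.
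\end{lemma}

\begin{proof}
Choose $H$ with $q_H>0$ on $\Sigma$, and $H'$ with $q_{H'}>0$ over a neighborhood $U$ of $Z$. Let $f$ be a tuple as above with zero set $Z$, and consider
$$(|f|^2+\eta^2)^\gamma H+\lambda H',\qquad0<\eta\leq1.$$
Fix $\gamma>0$ with $q_H-C\gamma H>0$ on $\Sigma$. By (\ref{conformal}), the first term has $q>0$ on $\Sigma$, with a positive lower bound independent of $\eta$ on the part of $\Sigma$ over $X\setminus U$. By (\ref{sum}), we can fix $\lambda>0$ so that the sum has $q>0$ on $\Sigma$ for all $\eta$. Over $Z$ the sum has $q\geq\lambda q_{H'}-C'\eta^{2\gamma}$, which is positive for small $\eta$.
\end{proof}

We show by induction on $d$ that $\Gamma|_A$ is good for every closed algebraic set $A$ of dimension $d$. By Lemma \ref{union}, we may take $A$ irreducible. If $A$ is a point, we use a metric equal to $e^{C|z|^2}h$ near it, with $C$ large.

Let $d\geq1$. Dualizing the given filtration and renaming $\varepsilon$, we get subbundles
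$$0=W_0\subset W_1\subset\dots\subset W_m=\nu^*E^*,$$
and on each $W_j/W_{j-1}$ a nondegenerate psh form for the twist $\nu^*(\alpha-3\varepsilon\omega)$. Let $B\subsetneq A$ be a closed algebraic set such that $\nu$ is an isomorphism over $A\setminus B$. Define closed sets
$$\Gamma_j=\Gamma|_B\cup\{(x,[\xi],[v]):x\in A\setminus B,\ \xi\in T_xA,\ v\in W_{j,x}\}.$$
The set $\Gamma_0=\Gamma|_B$ is good by induction. We claim

\begin{lemma}\label{step}
If $\Gamma_{j-1}$ is good, then $\Gamma_j$ is good.
\end{lemma}

Granting this, choose $H$ with $q_H>0$ on $\Gamma_m$, and let $f$ be a tuple of sections generating the ideal of $A$. At points of $A$ the form $dd^c|f|^2$ is semipositive, and on $A\setminus B$ its kernel is $TA$. By (\ref{conformal}) and compactness, $e^{C|f|^2}H$ has $q>0$ on $\Gamma|_A$ for large $C$. This completes the induction, and the case $A=X$ is Theorem \ref{thm 4}.

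\begin{proof}[Proof of Lemma \ref{step}]
Let $G$ be the given form on $W_j/W_{j-1}$, and write $h$ also for the metric induced on this bundle. We smooth $G$ by a single convolution on an affine open set, and cut it off near the boundary of that set.

\emph{Step 1: smoothing.} Choose a section $\sigma$ of a positively curved line bundle on $X$, with $|\sigma|\leq1/2$, which vanishes on $B$ but not identically on $A$. We can arrange that the affine variety $A_0=A\setminus\{\sigma=0\}$ has an \'etale morphism $z:A_0\to\CC^d$, and that $W_j/W_{j-1}$ has an algebraic frame on $A_0$. Fix $b>0$ so small that $G'=|\sigma|^{2b}G$ is psh for the twist $\alpha-2\varepsilon\omega$. Since $Y$ is compact, $G'\leq C|\sigma|^{2b}h$.

The fields $\partial/\partial z_i$, the frame, and their duals are regular on $A_0$, so they grow at most like a power of $1/|\sigma|$. In these coordinates and this frame, the same is then true of the matrices of $\alpha,\omega,h$, of the inverses of the last two, and of the first derivatives of these matrices and of $\log|\sigma|$. Hence there is $a>1$ with the following property for all small $\eta$. If $x\in A$ and $|\sigma(x)|>\eta/2$, then the branch of $z^{-1}$ through $x$ exists on the ball of radius $\delta=\eta^a$ about $z(x)$. On this ball, the matrix of $|\sigma|^{2b}h$ stays within a factor $2$ of its value at $x$, and the matrix of $\alpha-2\varepsilon\omega$ stays within $\varepsilon\omega(x)$ of its value at $x$.

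So the convolution $G_\eta=G'*\rho_\delta$ with a standard mollifier is defined and smooth on $A\cap\{|\sigma|>\eta/2\}$. Each translate of $G'$ which enters it is psh for the twist $\alpha-\varepsilon\omega$, and therefore so is $G_\eta$. Thus
\begin{equation}\label{upper}
q_{G_\eta}(\xi,v)\geq\varepsilon\,G_\eta(v),\qquad G_\eta\leq C|\sigma|^{2b}h.
\end{equation}

Let $p=2ad/b$. Let $Z\subset A$ be the union of $A\setminus A_0$ and the image of the set where $(\det G)^{-p}$ is not locally integrable. By \cite[Theorem 4.4.5]{Ho}, $Z$ is a proper algebraic subset of $A$. On a compact set $K\subset A\setminus Z$, concavity of $\log\det$ and Jensen's inequality give, for small $\eta$,
$$\det G_\eta\geq\exp\big((\log\det G')*\rho_\delta\big)\geq\big((\det G')^{-p}*\rho_\delta\big)^{-1/p}\geq C_K^{-1}\delta^{2d/p}=C_K^{-1}\eta^b.$$
The eigenvalues of $G_\eta$ are bounded above, so for some $\kappa_K>0$,
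\begin{equation}\label{lower}
G_\eta\geq\kappa_K\,\eta^b\,h\quad\text{on }K.
\end{equation}

\emph{Step 2: gluing on $W_j$.} By the induction on $d$ and Lemma \ref{union}, there is a smooth metric $H$ on $E^*$ with $q_H>0$ on $\Gamma_{j-1}\cup\Gamma|_Z$. Put $\psi=\log|\sigma|^2$. Off $\{\sigma=0\}$ we have
\begin{equation}\label{weight}
dd^c\log(|\sigma|^2+\eta^2)(\xi,\bar\xi)\geq-C_0+\frac{\eta^2|\sigma|^2}{(|\sigma|^2+\eta^2)^2}\,|\partial\psi(\xi)|^2.
\end{equation}
Fix $0<\gamma<b/2$ so small that $q'=q_H-C_0\gamma H$ is still positive on $\Gamma_{j-1}\cup\Gamma|_Z$. Choose an open neighborhood $U$ of $Z$ in $X$ over which $q'$ has a positive lower bound, and let $K=A\setminus U$.

Let $\chi=\chi_0(\psi-\log\eta^2)$, where $\chi_0$ is smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. We view $G_\eta$ as a semidefinite form on $W_j$, and define a metric on $W_j$ over $A_0$ by
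\begin{equation}\label{glue}
H_\eta=(|\sigma|^2+\eta^2)^\gamma H+M\eta^{-b}\chi^2G_\eta.
\end{equation}
We check that $q_{H_\eta}(\xi,v)>0$ for unit vectors $\xi\in TA_0$ and $v\in W_j$, if $M$ is large and then $\eta$ is small. We use (\ref{sum}), (\ref{conformal}), and the fact that restricting $H$ to $W_j$ does not decrease $q$. There are three regions.

On $K$ we have $\chi=1$ for small $\eta$. If $\hat v$ is the class of $v$ in $W_j/W_{j-1}$, then (\ref{upper}) and (\ref{lower}) give
$$q_{H_\eta}\geq(|\sigma|^2+\eta^2)^\gamma q'+M\varepsilon\kappa_K|\hat v|^2.$$
The coefficient of $q'$ lies between two positive constants, and $q'>0$ where $\hat v=0$. By compactness we can fix $M$, independently of $\eta$, so that the right side is positive.

The transition region $T_\eta=A\cap\{0\leq\psi-\log\eta^2\leq1\}$ lies in $U$ for small $\eta$. There $G_\eta\leq C\eta^{2b}h$. Where $\chi>0$ we have
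$$\chi^2(\log\chi^2)_{\xi\bar\xi}=2\chi\chi_{\xi\bar\xi}-2|\chi_\xi|^2\geq-C\big(1+|\partial\psi(\xi)|^2\big),$$
and where $\chi=0$ the $2$-jet of $\chi^2G_\eta$ vanishes. Together with (\ref{weight}), this gives on $T_\eta$
$$q_{H_\eta}\geq\big(\kappa\,\eta^{2\gamma}-CM\eta^{b}\big)\big(1+|\partial\psi(\xi)|^2\big),$$
with $\kappa>0$ and $C$ independent of $\eta$. This is positive for small $\eta$ because $2\gamma<b$.

On the rest of $A_0\cap U$ the function $\chi$ is locally constant. So the first term of (\ref{glue}) has $q>0$ there, and the second has $q\geq0$. We now fix $\eta$.

\emph{Step 3: from $W_j$ to $E^*$.} The second term of (\ref{glue}) has compact support in $A_0$. Extend it to a smooth semidefinite form on $E^*$ over $X$ which vanishes near $\{\sigma=0\}$. Then (\ref{glue}) defines a smooth metric $\tilde H$ on $E^*$, and $q_{\tilde H}>0$ over an open neighborhood $U'$ of $A\cap\{\sigma=0\}$.

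Choose a smooth semidefinite form $J$ on $E^*$ which vanishes near $\{\sigma=0\}$, and whose kernel contains $W_j$ on $A_0$ and equals $W_j$ on $A\setminus U'$. In a holomorphic frame along $A_0$ adapted to $W_j$, formula (\ref{levi}) gives $L_J(\xi,v,w)=J(w)$ for $\xi\in TA_0$ and $v\in W_j$. Hence
$$q_{\tilde H+\lambda J}(\xi,v)=\min_{w}\big(L_{\tilde H}(\xi,v,w)+\lambda J(w)\big)$$
is nondecreasing in $\lambda$. Over $A\setminus U'$, its limit as $\lambda\to\infty$ is the minimum of $L_{\tilde H}$ over $w\in W_j$, which is $q_{H_\eta}(\xi,v)>0$. By compactness, for large $\lambda$ we have $q_{\tilde H+\lambda J}>0$ on the part of $\Gamma_j$ over $A\setminus U'$. On the part over $U'$, which includes $\Gamma|_B$, it is at least $q_{\tilde H}>0$. So $\Gamma_j$ is good.
\end{proof}

\section{Examples}\label{examples}

\begin{example}
The signature of a surface $X$ is $(c_1(X)^2-2c_2(X))/3$. Apply Theorem \ref{thm 2} to the cotangent bundle. We find that a projective surface of positive signature has a Hermitian metric whose Chern connection has negative holomorphic bisectional curvature if and only if its cotangent bundle is ample. We do not claim that the metric is K\"ahler.
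\end{example}

\begin{example}
Let $X$ be a smooth surface in a projective fourfold $Z$, with normal bundle $N$. Schneider \cite{Sc} proved that $Z\setminus X$ is $2$-convex if $N$ is Griffiths positive. The Hartshorne--Schneider conjecture asked for the same conclusion when $N$ is ample, and this is false \cite{LW}. By Theorem \ref{thm 2}, it is true whenever $c_1(N)^2>2c_2(N)$.
\end{example}

\begin{example}
The counterexample of \cite{DX1} has $c_1^2/c_2=5/3$, and those of \cite{LW} have $c_1^2/c_2=16/13$, in agreement with Theorem \ref{thm 2}. To see both sides of the bound in one family, take $(m,d)=(26,15)$ in Section \ref{pf3}, so that $\ell=5$. We are then considering stable rank two bundles on $\PP^2$ with $4c_2-c_1^2=675$, and $c_1$ is odd. The general such bundle is ample exactly when $c_1\geq17$. For $c_1=17,19,21,23$, some ample members are not Kobayashi semipositive, by Lemmas \ref{norm} and \ref{deform}. For $c_1\geq27$, every ample member is Griffiths positive.
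\end{example}

\end{document}
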